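\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\setlist{nosep}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\spn}{span}

\title{Integer programs with bounded subdeterminants:\\ a rounding algorithm with constant additive error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Integer programs whose constraint matrix has all maximal subdeterminants at most a constant $\Delta$ in absolute value are conjectured to be solvable in polynomial time. This is open for every $\Delta\ge 3$, and the known algorithms need further structure in the matrix.

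We give a rounding algorithm that works for every $\Delta$ and needs no further structure. Starting from any feasible integer point, it finds a feasible integer point that is at least as good and whose slacks differ from those of a given optimal fractional solution by at most a constant $F(\Delta)$. The running time is polynomial, with an exponent independent of $\Delta$. In particular, given a feasible point, one can optimize any row of the matrix up to an additive constant. Doing so exactly would settle the feasibility version of the conjecture.

As a consequence, the proximity bound $n\Delta$ of Cook, Gerards, Schrijver and Tardos can be replaced by a function of $\Delta$ alone when the right-hand side is integral. The algorithm only solves linear programs and lattice membership problems. Its analysis combines a potential function argument with Ramsey's theorem, and uses no structure theory for graphs or matroids.
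\end{abstract}

\section{Introduction}\label{sec:intro}

Total unimodularity is the best known reason for an integer program (IP) to be easy, and it is natural to ask how far this condition can be relaxed. Consider
\begin{equation}\label{IP}
\max\{p^\intercal z : Mz\le b,\ z\in\Z^n\},\tag{IP}
\end{equation}
where $M\in\Z^{m\times n}$ and $b\in(\Z\cup\{+\infty\})^m$. We call $M$ \emph{$\Delta$-modular} if it has rank $n$ and all its $n\times n$ subdeterminants are at most $\Delta$ in absolute value. We call it \emph{totally $\Delta$-modular} if all its subdeterminants obey this bound. Appending the rows of an identity matrix, with right-hand side $+\infty$, turns a totally $\Delta$-modular matrix into a $\Delta$-modular one.

A conjecture going back to Shevchenko~\cite{She} states that \eqref{IP} is solvable in polynomial time for every fixed $\Delta$. Artmann, Weismantel \& Zenklusen~\cite{AWZ} proved it for $\Delta=2$, building on work of Veselov \& Chirkov~\cite{VC}. It remains open for all $\Delta\ge3$, see~\cite{FGH}. Polynomial-time algorithms are known for totally $\Delta$-modular matrices of special shape. Fiorini, Joret, Weltge \& Yuditsky~\cite{FJWY} handle two nonzeros per row or per column. Aprile et al.~\cite{AFJ} handle transposed network matrices with a constant number of extra rows and columns, and Kober~\cite{Kob} handles two nonzeros in most rows. There are also randomized feasibility algorithms when all maximal subdeterminants lie in $\{0,\pm\Delta\}$ and $\Delta\le4$~\cite{NSZ,NNSZ}. These results rest on Seymour's decomposition of regular matroids or on graph minor theory.

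For general matrices, the main tool has been the theorem of Cook, Gerards, Schrijver \& Tardos~\cite{CGST}. Its proof moves any feasible integer point, without loss in the objective, to within distance $n\Delta$ of an optimal solution of the linear programming (LP) relaxation. Paat, Weismantel \& Weltge~\cite{PWW} conjectured that the distance between LP and IP optima does not depend on $n$, and the question is raised again in~\cite{AFJ}. The best general bound we know of, due to Celaya, Kuhlmann, Paat \& Weismantel~\cite{CKPW}, replaces the factor $n$ by $(4n+2)/9$. Bounds independent of $n$ are known when the maximal subdeterminants lie in $\{0,\pm k,\pm2k\}$~\cite{VC,NSZ,CKPW}, for standard-form programs with few equations~\cite{EW,KX}, and for totally unimodular systems with few extra rows~\cite{AFJ}.

\subsection{Main contribution}

For $u\in\Z^m$ and $v\in\R^m$, write $u\sqsubseteq v$ if $u_iv_i\ge0$ and $|u_i|\le\lceil|v_i|\rceil$ for all $i$. Our main result rounds an arbitrary point with constant error, while keeping the sign of every row and never passing the next integer.

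\begin{theorem}\label{thm:main}
For every $\Delta$ there are a constant $F(\Delta)$ and an algorithm that, given a $\Delta$-modular matrix $M\in\Z^{m\times n}$ and $x\in\Q^n$, finds $z\in\Z^n$ with
\[
Mz\sqsubseteq Mx\qquad\text{and}\qquad\|M(x-z)\|_\infty\le F(\Delta).
\]
The running time is bounded by a polynomial in the input size whose degree does not depend on $\Delta$.
\end{theorem}

The relation $\sqsubseteq$ is what preserves feasibility, as the following corollary shows.

\begin{corollary}\label{cor:main}
Let $M$ be $\Delta$-modular. Given $x\in\Q^n$ with $Mx\le b$ and any $z^0\in\Z^n$, one can find $z\in\Z^n$ with the following properties within the time bound of Theorem~\ref{thm:main}.
\begin{enumerate}
\item We have $\|M(x-z)\|_\infty\le F(\Delta)$. In particular, $z$ violates no constraint by more than $F(\Delta)$.
\item Every constraint satisfied by $z^0$ is satisfied by $z$.
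\item If $z^0$ is feasible for \eqref{IP} and $x$ is optimal for the LP relaxation, then $z$ is feasible and $p^\intercal z\ge p^\intercal z^0$.
\end{enumerate}
\end{corollary}

Suppose that $p^\intercal$ or $-p^\intercal$ is a row of $M$. For instance, we may be maximizing one variable over a totally $\Delta$-modular system, which generalizes the maximum flow problem. Given a feasible point, Corollary~\ref{cor:main} solves \eqref{IP} up to the additive error $F(\Delta)$ and violates no constraint. This problem contains the whole difficulty of $\Delta$-modular feasibility: an exact algorithm would let us enforce the constraints of $Mz\le b$ one at a time, each time minimizing the next row subject to the earlier ones. We do not obtain an exact algorithm, so the conjecture itself stays open.

Taking $z^0$ to be an optimal solution answers the proximity question above.

\begin{corollary}\label{cor:prox}
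Let $M$ be totally $\Delta$-modular and let $x^*$ be an optimal solution of the LP relaxation. If \eqref{IP} is feasible, then it has an optimal solution $z^*$ with $\|x^*-z^*\|_\infty\le F(\Delta)$.
\end{corollary}

A proximity bound alone does not give Corollary~\ref{cor:main}. It says that a certain box contains a feasible point, but searching that box is again a $\Delta$-modular IP.

\subsection{Approach}

We reduce Theorem~\ref{thm:main} to a flow problem. We are given $x\in[0,1]^E$ with $Ax=0$ that puts a large total weight on a set $P$ of identical columns of $A$. The task is to find a $0/1$ vector in $\ker A$ that uses $P$.

The algorithm maintains a set $W$ of boundedly many variables and enumerates their values. For a suitable choice of values, linear programming either completes them to a $0/1$ solution, or yields a few more variables whose removal at least halves the largest normalized subdeterminant outside $W$. The second outcome can occur at most $\log_2\Delta$ times.

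Most of the paper shows that a suitable choice exists. This takes three steps. First, if a set $X$ of columns already exhibits the largest normalized subdeterminant, then $X$ can absorb rounding errors: any $s$ other variables can be rounded exactly, with error $O(\log s)$ on $X$. Second, if there are many solutions with disjoint supports, this error can be removed altogether. Third, disjoint solutions can be found after discarding all constraints that play no role for sparse choices on $W$.

Several ingredients have earlier sources. Correcting a vertex by fewer than $\Delta$ columns goes back to Gomory~\cite{Gom}, and zero-sum arguments in finite groups drive the proximity bounds of~\cite{PWW,NSZ}. Quadratic potentials for rounding are standard in discrepancy theory, see~\cite{LM}. Our use of Ramsey's theorem follows the construction of spreading models by Brunel \& Sucheston~\cite{BS}. Keeping one certifying cut for each demand pattern is in the spirit of the cut-covering sets of Kratsch \& Wahlstr\"om~\cite{KW}.

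\section{Overview}\label{sec:overview}

This section introduces the terminology and states the intermediate results. Their proofs come later.

\subsection{Configurations and flows}

A \emph{configuration} is a finite family $(a_e)_{e\in E}$ of rational vectors, which we view as the columns of a matrix $A$. For $X\subseteq E$, let $\Lambda(X)$ be the lattice generated by $(a_e)_{e\in X}$ and let $\spn X$ be its linear span. A \emph{basis} of $X$ is a maximal linearly independent subset. Put
\[
\delta(X):=\max\{[\Lambda(X):\Lambda(B)] : B\text{ is a basis of }X\}.
\]
For a matrix of full row rank, $\delta(E)$ is the largest maximal subdeterminant divided by the greatest common divisor of all of them. \emph{Throughout, configurations satisfy $\delta(E)\le\Delta$.}

We fix a set $P\subseteq E$ whose vectors are all equal. We write $x(S)=\sum_{e\in S}x_e$, and $\chi^S$ denotes the incidence vector of $S$. A \emph{flow} is a vector $x\in\ker A$ with $x\ge0$, and its \emph{value} is $\val(x):=x(P)$. It is a \emph{unit flow} if $x\le\one$. A set $Z\subseteq E$ is \emph{zero-sum} if $A\chi^Z=0$.

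\begin{theorem}\label{thm:flow}
For every $\Delta$ there are an integer $K(\Delta)\ge1$ and an algorithm that, given a configuration and a rational unit flow of value at least $K(\Delta)$, finds a zero-sum set that meets $P$. The running time is bounded by a polynomial whose degree does not depend on $\Delta$.
\end{theorem}

\subsection{Rounding with a reservoir}

Put $R(s):=\lceil\Delta^8\ln(\Delta(s+1))\rceil+1$. We call the set $X$ in the next lemma a \emph{reservoir}.

\begin{lemma}\label{lem:round}
Let $X\subseteq E$ satisfy $\delta(X)=\delta(E)$, let $U\subseteq E\setminus X$, and let $x\in\ker A$. Then there is $z\in\ker A$ that is integral on $U$ and satisfies
\[
\lfloor x_e\rfloor\le z_e\le\lceil x_e\rceil\quad(e\notin X),\qquad |z_e-x_e|\le R(|U|)\quad(e\in X).
\]
\end{lemma}

\subsection{Integrality on an interface}

An \emph{instance} consists of a configuration and sets $P\subseteq W\subseteq E$, with $P$ as above. We call $W$ the \emph{interface}. Restricting an instance to $X\subseteq E$ means intersecting $E$, $P$ and $W$ with $X$. A set $S\subseteq W$ is \emph{feasible} if some unit flow $x$ has $x_W=\chi^S$. A flow is \emph{$C$-light} if $x(W)\le C\val(x)$. A unit flow is \emph{basic} if it is integral on $P$ and all its nonzero entries are at least $1/\Delta$.

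The next lemma removes the error of Lemma~\ref{lem:round} when many disjoint reservoirs are available.

\begin{lemma}\label{lem:disjoint}
For all $\Delta$ and $c$ there is $k=k(\Delta,c)$ with the following property. Let $x^1,\dots,x^k$ be basic flows of positive value with pairwise disjoint supports $X_1,\dots,X_k$. Suppose that $\delta(X_j)=\Delta$ and $|X_j\cap W|\le c$ for all $j$. Then some unit flow of positive value is supported in $\bigcup_jX_j$ and is integral on $W$.
\end{lemma}

We then dispense with disjointness. It is important below that $\gamma$ does not depend on $K$.

\begin{proposition}\label{prop:interface}
There are positive integers $\gamma(\Delta,C)$ and $N(\Delta,C,K)$, defined for all positive integers $\Delta,C,K$, with the following property. If an instance has a $C$-light unit flow of value at least $N(\Delta,C,K)$, then it has a feasible set $S\subseteq W$ with
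\begin{equation}\label{eq:S}
A\chi^S\in\Lambda(E\setminus W),\qquad |S\cap P|\ge K,\qquad |S|\le\gamma(\Delta,C)\,|S\cap P|.
\end{equation}
\end{proposition}

\subsection{Enlarging the interface}

Given a set $S$ as in Proposition~\ref{prop:interface}, linear programming either finishes the job or makes progress.

\begin{lemma}\label{lem:halve}
Let $S\subseteq W$ be feasible with $A\chi^S\in\Lambda(E\setminus W)$. In polynomial time one can find either
\begin{enumerate}
\item a zero-sum set containing $S$, or
\item a unit flow $y$ with $y_W=\chi^S$ and a set $W'\subseteq\supp(y)\setminus W$ with $|W'|\le\Delta^2|S|$ and
\[
\delta\bigl(\supp(y)\setminus(W\cup W')\bigr)\le\tfrac12\,\delta(E\setminus W).
\]
\end{enumerate}
\end{lemma}

\subsection{Outline}

Section~\ref{sec:flows} collects elementary facts and proves Lemma~\ref{lem:round}. Section~\ref{sec:disjoint} proves Lemma~\ref{lem:disjoint}, and Section~\ref{sec:interface} proves Proposition~\ref{prop:interface}. Section~\ref{sec:algorithm} contains the algorithm and the remaining proofs. Section~\ref{sec:discussion} lists open questions.

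We use standard facts on linear programming and lattices from~\cite{Sch}. We also use that every vector of a linear subspace of $\R^E$ is a \emph{conformal} sum of support-minimal nonzero vectors of that subspace, meaning that no cancellation occurs in any coordinate~\cite{Roc}.

\section{Flows, cuts and rounding}\label{sec:flows}

\subsection{Lattice indices}

For $X\subseteq Y\subseteq E$, let $G(X,Y):=(\Lambda(Y)\cap\spn X)/\Lambda(X)$. This is a finite abelian group. To \emph{contract} $Z\subseteq E$ means to project all vectors along $\spn Z$ and then delete $Z$. The kernel of the resulting configuration is the coordinate projection of $\ker A$ onto $E\setminus Z$.

\begin{lemma}\label{lem:delta}\leavevmode
\begin{enumerate}
\item If $X\subseteq Y$, then $\delta(X)\,|G(X,Y)|\le\delta(Y)$.
\item Deleting, duplicating, negating or contracting elements does not increase $\delta(E)$.
\item Let $B$ be a basis of $E$ and $q=[\Lambda(E):\Lambda(B)]$. With respect to $B$, all vectors of $\Lambda(E)$ have coordinates in $\frac1q\Z$, and the coordinates of each $a_e$ are at most $\Delta/q$ in absolute value.
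\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a basis $B$ of $X$ attaining $\delta(X)$ and extend it to a basis $B'$ of $Y$. Since $\Lambda(B')\cap\spn X=\Lambda(B)$, the group $(\Lambda(Y)\cap\spn X)/\Lambda(B)$ embeds in $\Lambda(Y)/\Lambda(B')$. Its order is $\delta(X)|G(X,Y)|$.

(ii) Deletion is covered by (i), and duplication and negation are clear. Let $\pi$ be the projection along $\spn Z$ and let $B$ be a basis of the contraction. Together with a basis of $Z$, it forms a basis $B'$ of $E$, and $\Lambda(E)/\Lambda(B')$ maps onto $\pi\Lambda(E)/\pi\Lambda(B)$.

(iii) The first claim holds because $q\Lambda(E)\subseteq\Lambda(B)$. By Cramer's rule, a nonzero coordinate of $a_e$ at $f\in B$ has absolute value $[\Lambda(E):\Lambda(B-f+e)]/q$.
\end{proof}

Part (iii) has two consequences that we use repeatedly. First, any two nonzero entries of a support-minimal vector of $\ker A$ have ratio at most $\Delta$ in absolute value. Second, let $z$ be a vertex of $\{x\in\ker A:l\le x\le u\}$ with $l,u$ integral. Then the elements on which $z$ is fractional are linearly independent, and $z\in\frac1q\Z^E$ for some $q\le\Delta$.

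\subsection{Cuts and subflows}

A \emph{cut} is an integer vector $\eta$ orthogonal to $\ker A$ with $\|\eta\|_\infty\le\Delta$.

\begin{lemma}\label{lem:cut}
Let $S\subseteq W$.
\begin{enumerate}
\item If $S$ is not feasible, then some cut $\eta$ satisfies
\begin{equation}\label{eq:cut}
\eta(S)+\sum_{e\notin W}\max\{\eta_e,0\}\le-1.
\end{equation}
\item If some unit flow $x$ satisfies $\|x_W-\chi^S\|_1<1/\Delta$, then $S$ is feasible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h(\eta)$ be the left-hand side of \eqref{eq:cut}. It is the maximum of $\eta^\intercal x$ over the box $\{x\in[0,1]^E:x_W=\chi^S\}$. If this box misses $\ker A$, then $h(\eta)<0$ for some real $\eta\in(\ker A)^\perp$. Since $h$ is additive on conformal sums, we may take $\eta$ support-minimal. Then $\eta_e$ is, up to a common factor, a fixed coordinate of $a_e$ with respect to some basis of $E$. By Lemma~\ref{lem:delta}(iii), a positive multiple of $\eta$ is a cut. This proves (i). In the situation of (ii), such a cut would give $0=\eta^\intercal x\le h(\eta)+\Delta\|x_W-\chi^S\|_1<0$.
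\end{proof}

\begin{lemma}\label{lem:sub}\leavevmode
\begin{enumerate}
\item For every flow $x$ and every $D\subseteq E$ there is a flow $x'\le x$ that vanishes on $D$ and has $\val(x')\ge\val(x)-\Delta\,x(D)$.
\item Let $x$ be a $C$-light unit flow and let $t\le\val(x)$ be a positive integer. Then $\supp(x)$ supports a $C$-light basic flow of value $t$, which can be found by linear programming. Its support contains at most $\Delta Ct$ elements of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $x$ as a sum of nonnegative support-minimal vectors of $\ker A$, and drop those whose support meets $D$. The support of such a vector $g$ contains at most one element of $P$, because the vectors of $P$ are equal. Hence $g(P)\le\Delta\,g(D)$ for each dropped $g$.

(ii) The support of $x$ contains a set $P'$ of $t$ elements of $P$. Scale $x$ to value $t$ and replace its restriction to $P$ by $\chi^{P'}$. The result is a $C$-light unit flow. Now take a vertex minimizing $y(W)$ in the polytope of unit flows $y$ with $\supp(y)\subseteq\supp(x)$ and $y_P=\chi^{P'}$.
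\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

For an integer $t\ge0$ let
\[
Q_t:=\{z\in\ker A:\lfloor x\rfloor-t\chi^X\le z\le\lceil x\rceil+t\chi^X\},\qquad
\Phi(z):=\sum_{e\in U}(z_e-\lfloor x_e\rfloor)(\lceil x_e\rceil-z_e).
\]
The function $\Phi$ is concave, so its minimum $\varphi_t$ over $Q_t$ is attained at a vertex $z$. Let $D$ be the set of fractional coordinates of $z$. It is linearly independent, and each $z_e$ with $e\in D$ is at distance at least $1/\Delta$ from $\Z$.

We first construct a short vector $d\in\ker A$, supported on $Y:=D\cup X$, with $d-z\in\Z^E$. Since $\delta(X)\le\delta(Y)\le\delta(E)=\delta(X)$, Lemma~\ref{lem:delta}(i) shows that $G(Y,E)$ is trivial. Put $z':=z-\lfloor z\rfloor$. Then
\[
Az'=-A\lfloor z\rfloor\in\Lambda(E)\cap\spn Y=\Lambda(Y).
\]
Extend $D$ to a basis $B$ of $Y$. The group $\Lambda(Y)/\Lambda(B)$ has order at most $\Delta$, so each of its elements is a sum of at most $\Delta-1$ of the generators $a_e$, $e\in Y$. Hence $Az'=Au+Aw$ for integer vectors $u$ and $w$ supported on $Y$ and $B$ respectively, with $\|u\|_1\le\Delta-1$.

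Put $d:=z'-u-w\in\ker A$. The vector $d+u$ is supported on $B$ and satisfies $A(d+u)=Au$. By Lemma~\ref{lem:delta}(iii), its entries are at most $\Delta(\Delta-1)$ in absolute value. Therefore $\|d\|_\infty\le\Delta^2$. Also $|d_e|\ge1/\Delta$ for all $e\in D$, since $d-z$ is integral.

It follows that both points $z\pm\Delta^{-3}d$ lie in $Q_{t+1}$. Averaging $\Phi$ over them gives
\[
\varphi_{t+1}\le\Phi(z)-\Delta^{-6}\sum_{e\in U}d_e^2\le\varphi_t-\Delta^{-8}|D\cap U|\le(1-\Delta^{-8})\varphi_t .
\]
Since $\varphi_0\le|U|/4$, we get $\varphi_t<1/(4\Delta)$ for $t=R(|U|)-1$. A vertex that is fractional somewhere on $U$ has $\Phi\ge1/(2\Delta)$. So for this $t$, the minimizing vertex has all the required properties.\qed

\section{Combining disjoint flows}\label{sec:disjoint}

This section proves Lemma~\ref{lem:disjoint}. We repeatedly double a flow and round its error again, which makes the error exponentially small relative to the flow. We then spread the large weights over many of the sets $X_j$. Ramsey's theorem makes these sets interchangeable, as long as their order is respected.

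Fix $\Delta$ and $c$, and suppose for a contradiction that there are counterexamples with arbitrarily many flows. We call the sets $X_j$ \emph{pieces}. Any subfamily of the pieces of a counterexample is again a counterexample. For each $j$, list the elements of $X_j\cap W$ as $e_{j,1},\dots,e_{j,c}$, with repetitions if necessary, so that $e_{j,1}\in P$. Then $x^j$ equals $1$ at $e_{j,1}$.

Since $R$ grows logarithmically, we can fix a positive integer $T$ with $(\Delta+1)R(2Tc)\le T$.

\begin{claim}\label{cl:round}
Let $x$ be a flow vanishing on $X_j$, and let $U$ be a set of at most $2Tc$ elements outside $X_j$. Then there is a flow that is integral on $U$, lies between $\lfloor x\rfloor$ and $\lceil x\rceil$ outside $X_j$, and is at most $T$ on $X_j$.
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:round} with reservoir $X_j$ and add $\Delta R(2Tc)\,x^j$.
\end{proof}

\subsection{Words}

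A \emph{state} is a vector in $\{0,1\}^c$. A \emph{letter} is a pair $(\mu,s)$, where the \emph{weight} $\mu$ is a positive integer and $s$ is a state or the symbol $*$. A \emph{word} is a finite sequence of letters, and its \emph{size} is the sum of its weights. A flow $x$ \emph{realizes} the word $(\mu_1,s_1)\cdots(\mu_\ell,s_\ell)$ on the tuple $j_1<\dots<j_\ell$ if
\begin{itemize}
\item $x$ is supported in $X_{j_1}\cup\dots\cup X_{j_\ell}$,
\item $x\le\mu_t$ on $X_{j_t}$ for all $t$, and
\item the entries of $x$ at $e_{j_t,1},\dots,e_{j_t,c}$ form the vector $\mu_ts_t$ whenever $s_t\ne*$.
\end{itemize}

For each $h$, there are finitely many words of size at most $h$. Color every increasing tuple of length at most $h$ by the set of such words that can be realized on it. By Ramsey's theorem, there is a counterexample with $h$ pieces in which the color of a tuple depends only on its length. A diagonal argument over $h$ now yields a set $\mathcal W$ of words with the following property.

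\begin{quote}
For every $h$ there is a counterexample with at least $h$ pieces in which each word of size at most $h$ can be realized on all increasing tuples of its length if it belongs to $\mathcal W$, and on none otherwise.
\end{quote}

Each argument below takes place in such a counterexample, with $h$ large enough.

Call a word \emph{good} if it belongs to $\mathcal W$, contains a state whose first entry is $1$, and has exactly one letter with symbol $*$, whose weight is $T$. We call that letter the \emph{star}. A good word exists: Claim~\ref{cl:round}, applied to $x^1$ with $U=X_1\cap W$ and $j=2$, realizes a word $(1,s)(T,*)$ in which the first entry of $s$ is $1$.

\begin{claim}\label{cl:double}
Let $w$ be a good word. Double all its weights, replace the star by a block of $2T$ consecutive letters of weight $1$, and insert a new letter $(T,*)$ at any prescribed position. Then the letters of the block can be given states so that the resulting word is good.
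\end{claim}

\begin{proof}
Assign pieces, in increasing order, to the positions of the new word. For each of the $2T$ pieces of the block, realize $w$ with its star on that piece and its other letters on their assigned pieces. Add these $2T$ flows and divide by $T$. The result satisfies the conditions for all the doubled letters, is at most $1$ on the pieces of the block, and vanishes on the piece $X_j$ of the new star. Apply Claim~\ref{cl:round}, letting $U$ consist of the elements of $W$ in the pieces of the block. Outside $X_j$, this preserves integer entries and integer upper bounds.
\end{proof}

We need every state to have heavy letters at both ends.

\begin{claim}\label{cl:ends}
There are good words $w_0,w_1,\dots$, each obtained from the previous one by Claim~\ref{cl:double}, such that in $w_i$ the first and the last occurrence of every state have weight at least $2^i$.
\end{claim}

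\begin{proof}
Call a state \emph{enclosing} in a good word if it occurs on both sides of the star. Start with a good word $v_0$ that has the largest possible number of enclosing states. Obtain $v_{i+1}$ from $v_i$ by Claim~\ref{cl:double}, placing the new star directly after the new block. Ignoring weights, $v_i$ arises from $v_0$ by inserting $i$ blocks directly before the star.

Suppose that a state that is not enclosing in $v_0$ occurs twice in these blocks. Apply Claim~\ref{cl:double} to $v_i$, placing the new star between the two occurrences. This state becomes enclosing, and all enclosing states of $v_0$ remain so. This contradicts the choice of $v_0$.

Hence there is $i_0$ such that the blocks inserted after step $i_0$ contain only states that are enclosing in $v_0$. No letter of such a block is the first or last occurrence of its state. So $w_i:=v_{i_0+i}$ is as required.
\end{proof}

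\subsection{Spreading the weights}

Let $\sigma$ be the size of $w_0$ plus $T$. One step of Claim~\ref{cl:double} doubles the size and adds $T$, so $w_i$ has size at most $2^i\sigma$. Its length $\ell$ grows only linearly with $i$. Fix $\varepsilon>0$ with $1/\varepsilon\in\Z$ and
\begin{equation}\label{eq:eps}
c(4\sigma+1)\varepsilon<1/\Delta .
\end{equation}

Let $s_1,\dots,s_\ell$ be the symbols of $w_i$, and let $\lambda_1,\dots,\lambda_\ell$ be its weights divided by $2^i$. For each state $s$ occurring in $w_i$, put $\pi_s:=\sum_{t:s_t=s}\lambda_t$. Then $\pi_s\ge1$ and $\sum_s\pi_s\le\sigma$. By Dirichlet's theorem on simultaneous approximation, there is an integer $q$ with $1\le q\le\varepsilon^{-2^c}$ such that, for $Q:=2\ell q$, each $Q\pi_s$ is within $\varepsilon$ of an integer $n_s$. Note that $Q\le n_s\le2Q\pi_s$. Since $Q$ is bounded by a linear function of $i$, we can fix $i$ so large that
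\begin{equation}\label{eq:small}
QT2^{-i}\le\varepsilon .
\end{equation}

Give the $t$-th letter the interval $I_t:=[t/\ell,\,1+t/\ell)$. Any two of these intervals intersect. For a state $s$ occurring in $w_i$, consider the measure on $\R$ with density $Q\sum_{t:s_t=s}\lambda_t\one_{I_t}$. Its total mass is $Q\pi_s$. It is supported on a single interval, namely the union of the intervals of the first and last occurrence of $s$. By Claim~\ref{cl:ends}, the density there is at least $Q\ge2\ell$.

Cut this interval into $n_s$ half-open intervals of equal mass $m_s:=Q\pi_s/n_s$, and call them \emph{$s$-slots}. We have $|m_s-1|\le\varepsilon/Q$, so each $s$-slot has length less than $1/\ell$. Also cut the interval of the star into $2\ell$ half-open \emph{$*$-slots} of equal length. Order all slots by their left endpoints, breaking ties arbitrarily, and assign distinct pieces to them in this order.

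For $\tau\in[0,1)$, send the $t$-th letter to the $s_t$-slot that contains $\tau+t/\ell$. The left endpoint of this slot lies in $(\tau+(t-1)/\ell,\ \tau+t/\ell]$. So the letters are sent to an increasing tuple of pieces. For each of the finitely many tuples that arise, fix a flow realizing $w_i$ on it, and let $y^\tau$ be the flow belonging to $\tau$. Put
\[
y:=\frac{Q\,2^{-i}}{1+\varepsilon/Q}\int_0^1y^\tau\,d\tau .
\]

This is a flow. Consider the piece $X_j$ of an $s$-slot, where $s$ is a state, and put $m_s':=m_s/(1+\varepsilon/Q)$. By the definition of the mass of a slot, $y\le m_s'$ on $X_j$, and the entries of $y$ at $e_{j,1},\dots,e_{j,c}$ form the vector $m_s's$. Here $1-2\varepsilon/Q\le m_s'\le1$. On the piece of a $*$-slot, \eqref{eq:small} gives $y\le\varepsilon/(2\ell)$. Hence $y$ is a unit flow.

Let $S$ be the set of elements of $W\cap\supp(y)$ that lie in the piece of an $s$-slot for some state $s$. Since $w_i$ is good, $S$ meets $P$. There are at most $2Q\sigma$ such slots, so \eqref{eq:eps} gives
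\[
\|y_W-\chi^S\|_1\le2Q\sigma\cdot c\cdot\frac{2\varepsilon}{Q}+2\ell\cdot c\cdot\frac{\varepsilon}{2\ell}<\frac1\Delta .
\]
By Lemma~\ref{lem:cut}(ii), $S$ is feasible in the instance restricted to $\bigcup_jX_j$. So we did not have a counterexample, and Lemma~\ref{lem:disjoint} is proved.\qed

\section{Reduction to disjoint flows}\label{sec:interface}

We prove Proposition~\ref{prop:interface} by induction on $\Delta$. For $\Delta=1$, basic flows are integral. By Lemma~\ref{lem:sub}(ii) we may then take $\gamma(1,C):=C$ and $N(1,C,K):=K$.

Let $\Delta\ge2$. Define
\[
C_1:=4\Delta C,\quad K_1:=N(\Delta-1,C_1,1),\quad c:=\Delta C_1K_1,\quad k_1:=k(\Delta,c),
\]
and put $\gamma(\Delta,C):=\max\{ck_1,\gamma(\Delta-1,2C)\}$. None of these numbers depends on $K$. Given $K$, define
\[
K_2:=N(\Delta-1,2C,K),\quad g:=K+\Delta,\quad k:=2gk_1,\quad r:=gck_1 .
\]
Let $H$ be a sufficiently large multiple of $k$, and let $N=N(\Delta,C,K)$ be sufficiently large in terms of $H$. Constants hidden in $O(\cdot)$ depend only on $\Delta$, $C$ and $K$. Let $x$ be a $C$-light unit flow of value at least $N$.

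\subsection{The relevant constraints}

By Lemma~\ref{lem:sub}(ii), there is a $C$-light basic flow $x^0$ of value $H$. Put $W_0:=W\cap\supp(x^0)$ and $P_0:=P\cap W_0$, so that $|W_0|\le\Delta CH$. For each infeasible $S\subseteq W_0$ with $|S|\le r$, fix a cut $\eta^S$ satisfying \eqref{eq:cut}. There are $H^{O(1)}$ such cuts. By \eqref{eq:cut}, the positive entries of $\eta^S$ outside $W$ sum to at most $\Delta r$. Hence the set
\[
U^+:=W_0\cup\{e\notin W:\eta^S_e>0\text{ for some }S\}
\]
has size $H^{O(1)}$. We may therefore assume that $N\ge2\Delta|U^+|$ and $N\ge2K_2$.

By Lemma~\ref{lem:sub}(i), some flow $x'\le x$ vanishes on $U^+$ and has at least half the value of $x$. It is $2C$-light. By Lemma~\ref{lem:sub}(ii), we get a $2C$-light basic flow $\rho$ of value $K_2$ whose support $X$ satisfies
\[
X\cap U^+=\varnothing\qquad\text{and}\qquad|X\cap W|=O(1).
\]
If $\delta(X)<\Delta$, the induction hypothesis for the instance restricted to $X$ gives the required set. So assume that $\delta(X)=\Delta$.

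Put $E_0:=\supp(x^0)\cup X$. Let $U$ be the set of elements of $E_0$ that lie in $W$ or in the support of some $\eta^S$. We claim that $|U|\le H^{O(1)}$. The flow $v:=x^0+\rho$ has support $E_0$, and its entries there lie in $[1/\Delta,2]$. For each of our cuts,
\[
0=(\eta^S)^\intercal v\le\Delta\,v(W)+2\Delta r-\tfrac1\Delta\,|\{e\in E_0\setminus W:\eta^S_e<0\}| .
\]
Since $v(W)=O(H)$, each cut has $O(H)$ nonzero entries in $E_0$, and the claim follows. Thus $R:=R(|U|)=O(\log H)$.

\subsection{Splitting the flow}

We work in the configuration $E_0$. By a \emph{rounding} of a kernel vector we mean the result of Lemma~\ref{lem:round} with reservoir $X$ and the set $U\setminus X$. Note that $P_0\subseteq U\setminus X$.

Let $y^0$ be a rounding of $x^0$. We construct kernel vectors $z^j$ and $y^j=y^{j-1}-z^j$ for $j=1,\dots,k$. All of them will be $0/1$ on $U\setminus X$, with $z^j(P_0)=H/k$ and $y^j(P_0)=(k-j)H/k$.

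Given $y^{j-1}$, form the vector $y^{j-1}/(k-j+1)$. Its entries on $P_0$ sum to $H/k$. Move this mass onto $H/k$ elements of $P_0$ at which $y^{j-1}$ equals $1$, one unit on each. The vector stays in the kernel, because the vectors of $P_0$ are equal. Let $z^j$ be a rounding of it. Then $0\le z^j\le y^{j-1}$ on $U\setminus X$, as required.

The restrictions of $z^1,\dots,z^k$ to $U\setminus X$ have pairwise disjoint supports. For $e\in X$ we have $|y^0_e|\le R+1$, and both $|y^j_e|$ and $|z^j_e|$ are at most $|y^{j-1}_e|+R$. So $|z^j_e|\le(k+2)R$ on $X$.

Now contract $E_0\setminus U$. The restriction of $z^j+\Delta(k+2)R\,\rho$ to $U$ is a flow in the contracted configuration. Its value is at least $H/k$, and its entries on $X$ are $O(\log H)$. Apply Lemma~\ref{lem:sub}(i) with $D=X\cap W$. We obtain a flow $f^j$ that vanishes on $X\cap W$, is at most $z^j$ on $U\setminus X$, and satisfies
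\[
\val(f^j)\ge H/k-O(\log H)\ge H/(2k).
\]
Since $\sum_jf^j(W_0)\le|W_0|\le\Delta CH$, at least $k/2$ of these flows satisfy $f^j(W_0)\le2\Delta CH/k\le C_1\val(f^j)$.

Form a new configuration $E'$ from the contracted one by deleting $X\cap W$ and replacing every other element of $U\cap X$ by sufficiently many copies. By Lemma~\ref{lem:delta}(ii), $\delta(E')\le\Delta$. We regard $E'$ as an instance with the sets $P_0\subseteq W_0$. Giving each $f^j$ its own copies turns these flows into unit flows with pairwise disjoint supports. By Lemma~\ref{lem:sub}(ii), $E'$ has $k/2=gk_1$ basic $C_1$-light flows of value $K_1$ with pairwise disjoint supports. Each support contains at most $c$ elements of $W_0$.

Passing to $E'$ discarded many constraints, but no small set has become feasible as a result.

\begin{claim}\label{cl:transfer}
If $S\subseteq W_0$ is feasible in $E'$ and $|S|\le r$, then $S$ is feasible in the original instance.
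\end{claim}

\begin{proof}
Take a unit flow in $E'$ that equals $\chi^S$ on $W_0$. Add up its entries over the copies of each element, and lift the result to a vector $y\in\ker A$ supported on $E_0$. Then $y_W=\chi^S$, $y\ge0$ on $U$, and $y\le1$ on $U\setminus X$.

Suppose that $S$ is infeasible. Every $e\notin W$ with $\eta^S_ey_e\ne0$ lies in $U$. If moreover $\eta^S_e>0$, then $e\in U^+$ and so $e\notin X$. Hence $\eta^S_ey_e\le\max\{\eta^S_e,0\}$ for all $e\notin W$. Now \eqref{eq:cut} gives $0=(\eta^S)^\intercal y\le-1$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:interface}}

Divide the $gk_1$ basic flows in $E'$ into $g$ groups of size $k_1$. In each group, the union of the supports carries a unit flow of positive value that is integral on $W_0$. If some support in the group has $\delta<\Delta$, this follows from the induction hypothesis and the choice of $K_1$. Otherwise it follows from Lemma~\ref{lem:disjoint}.

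We obtain disjoint sets $S_1,\dots,S_g\subseteq W_0$, each of which meets $P$ and has size at most $ck_1$. The corresponding flows have disjoint supports, so every union of these sets is feasible in $E'$. By Claim~\ref{cl:transfer}, every such union is feasible in the original instance.

In particular, $A\chi^{S_i}\in\spn(E\setminus W)$. So $S_i$ defines an element of the group $G(E\setminus W,E)$, which has order at most $\Delta$ by Lemma~\ref{lem:delta}(i). Any sequence of $\Delta$ elements of this group has a nonempty subsequence with sum zero. Removing such subsequences repeatedly, we find a subfamily of more than $g-\Delta=K$ of the sets whose elements sum to zero. Its union $S$ is feasible and satisfies \eqref{eq:S}.\qed

\section{The algorithm}\label{sec:algorithm}

The constructions of the last two sections serve only to prove that a set $S$ exists. The algorithm finds it by enumeration.

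\subsection{Proof of Lemma~\ref{lem:halve}}

Put $a:=-A\chi^S\in\Lambda(E\setminus W)$. By trying to fix variables to zero one at a time, compute an inclusionwise minimal set $Y\subseteq E\setminus W$ for which
\[
Q:=\{x\in[0,1]^Y:A_Yx=a\}
\]
is nonempty. If $\one\in Q$, then $S\cup Y$ is zero-sum and we are done. Otherwise, pick a point of $Q$ and an element $e$ at which it is less than $1$.

By minimality, no point of $Q$ has a zero entry. Convexity then gives $Q=\{x\le\one:A_Yx=a\}$. Minimize $x_e$ over this polyhedron, obtaining an optimal solution $x$ and an optimal basis $B$ of $Y$. Then $x_f=1$ for all $f\in Y\setminus B$. Also $0<x_e<1$, so $e\in B$. Let $y$ be the unit flow that equals $x$ on $Y$ and $\chi^S$ elsewhere. Its support is $S\cup Y$.

Extend $B$ to a basis of $E$, and let $\alpha$ be the linear functional that gives the coordinate at $e$ with respect to this basis. Every solution $x'$ of $A_Yx'=a$ satisfies
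\[
x'_e=\alpha(a)-\sum_{f\in Y\setminus B}\alpha(a_f)\,x'_f .
\]
Optimality of $B$ means that $\alpha(a_f)\ge0$ for all $f\in Y\setminus B$. Put $W':=\{f\in Y\setminus B:\alpha(a_f)>0\}$. By Lemma~\ref{lem:delta}(iii),
\[
|W'|/\Delta\le\sum_{f\in W'}\alpha(a_f)=\alpha(a)-x_e\le\Delta|S| .
\]

Finally, consider the vector $a':=a-A\chi^{W'}=\sum_{f\in Y\setminus W'}x_fa_f$. It lies in $\Lambda(E\setminus W)\cap\spn(Y\setminus W')$. We have $\alpha(a')=x_e\notin\Z$, whereas $\alpha(a_f)\in\{0,1\}$ for all $f\in Y\setminus W'$. So $a'\notin\Lambda(Y\setminus W')$, and the group $G(Y\setminus W',E\setminus W)$ is nontrivial. Lemma~\ref{lem:delta}(i) gives $\delta(Y\setminus W')\le\delta(E\setminus W)/2$.\qed

\subsection{Proof of Theorem~\ref{thm:flow}}

Let $J:=\lfloor\log_2\Delta\rfloor+1$. Define $C_0,\dots,C_J$ forwards, and then $N_J,\dots,N_0$ backwards, by
\[
C_0:=1,\quad C_{j+1}:=(1+\Delta^2)\,\gamma(\Delta,C_j),\qquad N_J:=1,\quad N_j:=N(\Delta,C_j,N_{j+1}).
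\]
Put $K(\Delta):=N_0$. Round $j$ starts with an instance and a $C_j$-light unit flow of value at least $N_j$. For $j=0$ we take $W:=P$ and the given flow. For $j=0,\dots,J-1$, do the following.

\medskip
\begin{enumerate}[label=\arabic*.]
\item Compute a $C_j$-light basic flow of value $N_j$ by Lemma~\ref{lem:sub}(ii), and restrict the instance to its support. Now $|W|\le\Delta C_jN_j$.
\item Enumerate the subsets of $W$ to find a feasible set $S$ satisfying \eqref{eq:S} with $C=C_j$ and $K=N_{j+1}$. Such a set exists by Proposition~\ref{prop:interface}. Testing a subset takes one linear program and one lattice membership test.
\item Apply Lemma~\ref{lem:halve}. If it returns a zero-sum set, output this set, which meets $P$. Otherwise replace $E$, $P$ and $W$ by $\supp(y)$, $S\cap P$ and $S\cup W'$, and continue with the flow $y$.
\end{enumerate}
\medskip

In Step~3 we have $\val(y)=|S\cap P|\ge N_{j+1}$ and $y(S\cup W')\le(1+\Delta^2)|S|\le C_{j+1}\val(y)$. So the next round can start. The quantity $\delta(E\setminus W)$ is initially at most $\Delta$, does not increase in Step~1, and is at least halved whenever Step~3 continues. Since it is always at least $1$ and $2^J>\Delta$, the algorithm stops within $J$ rounds. The number of subsets enumerated depends only on $\Delta$, which gives the time bound.\qed

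\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $V:=M\R^n$, $L:=M\Z^n$ and $\bar L:=V\cap\Z^m$. Compute a rational matrix $A$ with $\ker A=V$, and view it as a configuration on $E=\{1,\dots,m\}$. For a basis $B$ of $E$, the group $\Z^m/(L+\Z^B)$ has order $|\det M_{E\setminus B}|\le\Delta$, where $M_{E\setminus B}$ consists of the rows outside $B$. This group maps onto $\Z^m/(\bar L+\Z^B)\cong\Lambda(E)/\Lambda(B)$. It also contains a copy of $\bar L/L$, because $V\cap\Z^B=\{0\}$. Hence
\[
\delta(E)\le\Delta\qquad\text{and}\qquad[\bar L:L]\le\Delta .
\]

\emph{A step in $\bar L$.} Let $t$ be a positive integer and let $K:=K(t\Delta)$. Given a rational $v\in V$ with $|v_i|\ge tK$, we can find
\begin{equation}\label{eq:step}
u\in\bar L\quad\text{with}\quad u\sqsubseteq v\quad\text{and}\quad t\le|u_i|\le tK .
\end{equation}
Indeed, scale $v$ down so that $|v_i|=tK$. Replace each $e\ne i$ by $\lceil|v_e|\rceil$ copies of $\operatorname{sign}(v_e)a_e$. Replace $i$ by a set $P$ of $K$ copies of $t\operatorname{sign}(v_i)a_i$. A basis contains at most one element of $P$, so the new configuration has $\delta\le t\Delta$. The vector $v$ gives a unit flow of value $K$ in it. The zero-sum set returned by Theorem~\ref{thm:flow} gives $u$.

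\emph{A step in $L$.} Put $t:=\Delta K(\Delta)$ and $F(\Delta):=tK(t\Delta)$. Suppose that $v\in V$ is rational and $|v_i|\ge F(\Delta)$. By \eqref{eq:step}, we find $u\in\bar L$ with $u\sqsubseteq v$ and $|u_i|\ge\Delta K(\Delta)$. Next apply \eqref{eq:step} with $1$ in place of $t$, first to $u$ and then to the successive remainders. This gives $u^1,\dots,u^\Delta\in\bar L$ with $u^j_i\ne0$ and $u^j\sqsubseteq u-u^1-\dots-u^{j-1}$. Since $[\bar L:L]\le\Delta$, two of the $\Delta+1$ partial sums agree modulo $L$. Their difference has the form $Mh$, where
\begin{equation}\label{eq:h}
h\in\Z^n,\qquad Mh\sqsubseteq v,\qquad (Mh)_i\ne0 .
\end{equation}

\emph{Iteration.} As in~\cite{CGST}, compute a decomposition $x=\sum_{j=1}^n\lambda_jg_j$ with $\lambda_j\ge0$, $g_j\in\Z^n$ and $\|Mg_j\|_\infty\le\Delta$, such that the sum $Mx=\sum_j\lambda_jMg_j$ is conformal. Such a decomposition exists by Carath\'eodory's theorem and Cramer's rule. Start with $z:=\sum_j\lfloor\lambda_j\rfloor g_j$. Then $Mz\sqsubseteq Mx$, and $v:=M(x-z)$ satisfies $\|v\|_\infty\le n\Delta$.

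While $|v_i|>F(\Delta)$ for some $i$, find $h$ as in \eqref{eq:h}, replace $z$ by $z+h$, and update $v$. Each new entry $(Mz)_e$ lies between the old one and one of $\lfloor(Mx)_e\rfloor$ and $\lceil(Mx)_e\rceil$. So the relation $Mz\sqsubseteq Mx$ is preserved. No term of $\sum_e\lfloor|v_e|\rfloor$ increases, and the $i$-th term decreases. Hence there are at most $mn\Delta$ iterations. All configurations that arise have $O(mn)$ elements, with a constant depending on $\Delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} to $x-z^0$, obtaining $h\in\Z^n$, and put $z:=z^0+h$. This gives (i). Since $Mh\sqsubseteq M(x-z^0)$, we have $(Mz)_i\le\max\{(Mz^0)_i,\lceil(Mx)_i\rceil\}$ for all $i$. As $\lceil(Mx)_i\rceil\le b_i$, this gives (ii).

For (iii), feasibility of $z$ follows from (ii). If constraint $i$ is tight at $x$, then $(M(x-z^0))_i\ge0$, and hence $(Mh)_i\ge0$. So $x-\varepsilon h$ is feasible for the LP relaxation for small $\varepsilon>0$. Optimality of $x$ gives $p^\intercal h\ge0$.
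\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prox}]
Append an identity matrix to $M$, with right-hand side $+\infty$. If $x^*$ is rational, apply Corollary~\ref{cor:main} with $x=x^*$ and an optimal integer solution $z^0$. The general case follows, because rational points are dense in the optimal face and a bounded set contains only finitely many integer points.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that, for every $\Delta$, a feasible solution of a $\Delta$-modular IP can be moved efficiently to within constant distance of an optimal fractional solution. Three questions remain.

First, the additive error stands between Corollary~\ref{cor:main} and the feasibility version of Shevchenko's conjecture. Our argument needs the freedom to choose the value of the flow, both in the use of Dirichlet's theorem and in the zero-sum arguments. Reaching a prescribed value seems to require a new idea.

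Second, our function $F$ comes from a compactness argument built on Ramsey's theorem, and we have made no attempt to estimate it. The matrix with the two rows $(1)$ and $(\Delta)$ and the point $x=(\Delta-1)/\Delta$ show that $F(\Delta)\ge\Delta-1$. We do not know whether Theorem~\ref{thm:main} holds with an error that is linear, or even polynomial, in $\Delta$.

Third, for totally unimodular systems with a constant number of extra rows, Aprile et al.~\cite{AFJ} prove more than proximity: an optimal solution is reached from a nearby point by adding boundedly many circuits. It would be interesting to know whether, for every $\Delta$-modular matrix, the difference between an LP optimum and some IP optimum is a combination of a number of circuits bounded in terms of $\Delta$.

\end{document}
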